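\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\od}{\overline{\xi}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\minrk}{minrk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\linspan}{span}

\begin{document}

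\title{\bf Polylogarithmic Hardness of Approximation for Orthogonality Dimension and Minrank over Every Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The orthogonality dimension of a graph and the minrank of its complement are algebraic lower bounds on its chromatic number. We prove that for some $c>0$, unless $\NP$ has quasi-polynomial time algorithms, no efficient algorithm distinguishes $3$-colorable graphs on $N$ vertices from graphs for which both quantities are at least $(\log N)^c$ over every field. With any constant in place of $(\log N)^c$, the problem is $\NP$-hard. Previously, hardness was known for constant and iterated-logarithmic gaps, through comparisons with the chromatic number that fail for the minrank over the reals. The polylogarithmic gap appears to be new even for coloring $3$-colorable graphs. The proof combines the Borsuk--Ulam theorem with a circle-valued code of polynomial dimension that replaces the long code.
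\end{abstract}

\section{Introduction}

The chromatic number $\chi(G)$ of a graph $G$ is the least number of colors in a vertex coloring with no monochromatic edge. Until recently, the widest gaps known to be $\NP$-hard for it were $3$ vs.~$6$~\cite{BBKO} and $k$ vs.~$\binom{k}{\lfloor k/2\rfloor}$~\cite{WZ}. In 2026, Fei, Minzer, and Wang~\cite{FMW} proved the $4$-to-$1$ Games Conjecture with perfect completeness, and deduced that the gap $3$ vs.~$k$ is $\NP$-hard for every constant $k$. They remark that under super-polynomial reductions, their method lets $k$ grow like an iterated logarithm with some fixed number of iterations. A preprint of OpenAI~\cite{OpenAI} gives a different proof for constant $k$, in which the graphs in the soundness case have no large independent set.

We study two linear-algebraic relaxations of coloring. The first goes back to Lov\'asz~\cite{Lovasz}. The orthogonality dimension $\od_\F(G)$ over a field $\F$ is the least $k$ such that the vertices of $G$ can be given non-self-orthogonal vectors of $\F^k$, with orthogonal vectors at the two ends of each edge. The second is the minrank of Haemers~\cite{Haemers}, which equals the optimal length of a linear index code~\cite{BBJK}. For every field,
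\begin{equation}\label{eq:sandwich}
\minrk_\F(\overline{G})\le \od_\F(G)\le\chi(G).
\end{equation}

Peeters~\cite{Peeters} showed that over any field, it is $\NP$-hard to test whether either parameter is at most $3$. Chawin and Haviv~\cite{CH} proved that for large $k$, the gap $k$ vs.~$2^{(1-o(1))k/2}$ is $\NP$-hard for the orthogonality dimension over $\R$ and for both parameters over finite fields. In these cases the parameter is $\Omega(\log\chi(G))$ (see~\cite{LS,CH}). Hence the result of~\cite{FMW} now gives the gap $3$ vs.~$k$ for every constant $k$, and a growing gap for coloring carries over at the cost of another logarithm.

This leaves two questions. The first is whether the gap can grow at a substantial rate with the size of the graph. The second concerns the minrank over infinite fields, to which the hardness of coloring does not transfer, since there are graphs with $\minrk_\R(\overline G)\le3$ and arbitrarily large chromatic number~\cite{CH}.

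\subsection{Our Contribution}

Our main result gives a polylogarithmic gap over all fields at once.

\begin{theorem}\label{thm:polylog}
There is a constant $c>0$ for which the following holds. Unless $\NP\subseteq\mathsf{DTIME}(2^{(\log n)^{O(1)}})$, no polynomial-time algorithm decides whether a given graph $G$ on $N$ vertices satisfies
\[\chi(G)\le3\qquad\mbox{or}\qquad \minrk_\F(\overline G)\ge(\log N)^c~\mbox{ for every field }\F.\]
\end{theorem}

By~\eqref{eq:sandwich}, the gap $3$ vs.~$(\log N)^c$ holds for the minrank and the orthogonality dimension over any field, and also for the chromatic number. To our knowledge, it is new for each of them. The same reduction settles all constant thresholds.

\begin{theorem}\label{thm:const}
For every field $\F$ and all integers $k_2>k_1\ge3$, the following problems are $\NP$-hard.
\begin{enumerate}
\item Decide whether a graph $G$ satisfies $\od_\F(G)\le k_1$ or $\od_\F(G)\ge k_2$.
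\item Decide whether a graph $G$ satisfies $\minrk_\F(G)\le k_1$ or $\minrk_\F(G)\ge k_2$.
\end{enumerate}
\end{theorem}

The new cases of Theorem~\ref{thm:const} concern infinite fields and include the minrank over $\mathbb Q$, $\R$, and $\mathbb C$. The condition $k_1\ge3$ cannot be relaxed unless $\mathsf P=\NP$, because each quantity in~\eqref{eq:sandwich} is at most $2$ exactly when $G$ is bipartite. Theorem~\ref{thm:polylog}, in contrast, is not claimed to be optimal. Its exponent $c$ is small, and we do not know how to obtain it by a polynomial-time reduction.

The architecture of our reduction comes from~\cite{OpenAI}. There, the vertices are circle-valued functions of the answers to tuples of Label Cover questions, formed as sums with varying amplitudes. Two vertices are adjacent if they are nearly antipodal in a shortest-path metric. Lists of answers are extracted from odd Lipschitz functions by a junta theorem. We add three ingredients.

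First, we turn a low-rank representation over any field into an odd Lipschitz map to a low-dimensional sphere. This is a metric version of the arguments behind the topological lower bounds on minrank of Haviv~\cite{Haviv} and of Alishahi and Meunier~\cite{AM}.

Second, since this map is nonzero at \emph{every} vertex, we can use the Borsuk--Ulam theorem in place of the Ramsey-theoretic alignment step of~\cite{OpenAI}. To exclude rank $k$, tuples of only $2k$ questions suffice.

Third, we avoid the long code. An answer has $k^{O(1)}$ bits, so using all functions of the answers would make the graph doubly exponential in a power of $k$. We instead view an answer as a polynomial and use only sums of functions of its individual evaluations. An algebraic argument shows that the low-frequency characters of this code correspond to small sets of answers. In the spirit of the short code of Barak et al.~\cite{Short}, this lets us lift functions to the long code in the analysis alone. The topological argument requires the lifted functions to be close to juntas with \emph{exponentially small} failure probability, and most of our work goes into this requirement.

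\subsection{Related Work}

\begin{itemize}
\item Bhangale, Krishna Priya, and Rubin-Toles~\cite{BKR} obtained polylogarithmic hardness for coloring $2$-colorable $3$-uniform hypergraphs. The use of topology in hardness of coloring goes back to Dinur, Regev, and Smyth~\cite{DRS}.
\item Chawin and Haviv~\cite{CH2} extended their results to nearly orthogonal representations and to low-rank matrix completion.
\item Our decoding lemma starts from the Hankel matrices used to decode BCH codes~\cite{Peterson}. Low-rank moment matrices also appear in the hardness results of~\cite{KS,GRT}. Our junta lemma is related to the theorems of Friedgut~\cite{Friedgut} and Bourgain~\cite{Bourgain}. Analytic continuation of noise operators, which we use for low-degree approximation, appears in a related role in~\cite{MN}.
\item The known algorithms remain far from our bound. A recent one colors $3$-colorable graphs with $O(N^{0.1537})$ colors~\cite{DKYY}.
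\end{itemize}

\subsection{Outline}
Section~\ref{sec:pre} lists the definitions and the known results that we use. Section~\ref{sec:odd} derives odd maps from low minrank. Section~\ref{sec:code} constructs and analyzes the code. Section~\ref{sec:hard} presents the reduction and proves Theorems~\ref{thm:polylog} and~\ref{thm:const}.

\section{Preliminaries}\label{sec:pre}

Write $[n]=\{1,\ldots,n\}$ and $\T=\R/\Z$. For functions $\phi,\phi'$ into $\T$, let $\|\phi-\phi'\|_\infty$ be the largest circle distance between their values at a common point. The Euclidean norm is denoted by $|\cdot|$, and $\|\cdot\|_p$ is the $L_p$ norm on a probability space. Tori and cubes carry the uniform measure.

\subsection{Orthogonality Dimension and Minrank}

We use the bilinear form $\langle u,w\rangle=\sum_iu_iw_i$ on $\F^k$.

\begin{definition}
Let $G$ be a graph and $\F$ a field. The quantity $\minrk_\F(\overline G)$ is the least $k$ for which there are vectors $u_x,w_x\in\F^k$, indexed by the vertices, such that $\langle u_x,w_x\rangle\ne0$ for all $x$, and $\langle u_x,w_y\rangle=0$ whenever $x$ and $y$ are adjacent in $G$. The quantity $\od_\F(G)$ is defined in the same way, with the added requirement $u_x=w_x$.
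\end{definition}

Equivalently, $\minrk_\F(\overline G)$ is the least rank of a matrix with nonzero diagonal entries and zeros on the edges of $G$. Assigning standard basis vectors to color classes proves~\eqref{eq:sandwich}.

\subsection{Label Cover}

A \emph{Label Cover instance with $R$ repetitions} is a nonempty list $\calE$ of constraints $(u,v,\pi)$. Here $u$ is a left question, $v$ is a right question, and $\pi:[7]^R\to[2]^R$ applies a surjection $[7]\to[2]$ in each coordinate. A labeling assigns elements of $[7]^R$ to left questions and elements of $[2]^R$ to right questions. It satisfies $(u,v,\pi)$ if $\pi$ maps the label of $u$ to the label of $v$. The \emph{value} is the largest fraction of constraints satisfied by a labeling. The PCP theorem and parallel repetition of the clause-variable game give the following.

\begin{theorem}[\cite{ALMSS,Raz}]\label{thm:LC}
There are a constant $\gamma>0$ and an algorithm that maps a $3$-CNF formula of size $n$ and an integer $R$, in time $n^{O(R)}$, to a Label Cover instance with $R$ repetitions. Its value is $1$ if the formula is satisfiable and at most $2^{-\gamma R}$ otherwise.
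\end{theorem}

\subsection{Analytic, Algebraic, and Topological Tools}

For $\sigma\in\{\pm1\}^\Sigma$ and $\nu\subseteq\Sigma$, put $\sigma^\nu=\prod_{y\in\nu}\sigma(y)$. The noise operator $T_\rho$ multiplies $\sigma^\nu$ by $\rho^{|\nu|}$.

\begin{theorem}[Hypercontractivity; see~\cite{OD}]\label{thm:hyper}
For $f:\{\pm1\}^\Sigma\to\R$, $p\ge2$, and $0\le\rho\le(p-1)^{-1/2}$, we have $\|T_\rho f\|_p\le\|f\|_2$. If $f$ has degree at most $w$, then $\|f\|_6\le5^{w/2}\|f\|_2$.
\end{theorem}

\begin{theorem}[{\cite[Chapter~III]{Stein}}]\label{thm:stein}
A symmetric Markov semigroup, continued to a complex time $z$, is a contraction on $L_p$ whenever $1<p<\infty$ and $|\arg z|\le\frac\pi2(1-|1-\frac2p|)$. In particular, it is a contraction on $L_8$ for $|\arg z|\le\pi/8$.
\end{theorem}

\begin{theorem}[Weil bound; see~\cite{AP}]\label{thm:weil}
An irreducible bivariate polynomial of total degree $\Delta$ over a field $\K$ of order $q$ has at most $q+\Delta^2\sqrt q$ zeros in $\K^2$.
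\end{theorem}

The reference treats absolutely irreducible polynomials. The remaining case follows from B\'ezout's theorem.

\begin{theorem}[Borsuk--Ulam; see~\cite{Matousek}]\label{thm:BU}
Every continuous odd map from the boundary of $[-1,1]^{r+1}$ to $\R^r$ has a zero.
\end{theorem}

\section{Minrank and Odd Maps}\label{sec:odd}

\begin{definition}\label{def:antipodal}
Let $X$ be a finite set with a pseudometric $\dist$, possibly taking the value $\infty$, and an isometric involution $x\mapsto\bar x$. Call $X$ \emph{separated} if $\dist(x,\bar x)>1/6$ for all $x$. In this case, let $G_X$ be the simple graph on $X$ in which $x$ and $y$ are adjacent if $\dist(\bar x,y)\le1/6$.
\end{definition}

\begin{lemma}\label{lem:odd}
Suppose that $X$ is separated and that $\minrk_\F(\overline{G_X})\le k$ for some field $\F$. Then there is a map $F:X\to\R^{2k}$ such that for all $x,y\in X$,
\[F(\bar x)=-F(x),\qquad |F(x)|=\tfrac12,\qquad |F(x)-F(y)|\le48k\cdot\dist(x,y).\]
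\end{lemma}

\begin{proof}
Let $u_x,w_x\in\F^k$ witness the bound on the minrank. For $s\in[0,1/6]$, put
\[U_s(x)=\linspan\{u_y\mid\dist(x,y)\le s\}.\]
Every $y$ in this definition is adjacent to $\bar x$. Thus $w_{\bar x}$ is orthogonal to $U_s(x)$ but not to $u_{\bar x}$, and so $U_s(x)\ne U_s(\bar x)$.

For subspaces $V,V'$, let $h_{V,V'}(x)$ be the length of the interval of those $s\in[0,1/6]$ for which $(U_s(x),U_s(\bar x))=(V,V')$. If $\dist(x,y)=\eta$, then $U_{s-\eta}(x)\subseteq U_s(y)\subseteq U_{s+\eta}(x)$ whenever these spaces are defined, and similarly for $\bar x$ and $\bar y$. Hence $h_{V,V'}$ is $2$-Lipschitz.

Fix a total order on the subspaces that occur. For $j\in[2k]$, define
\[\widehat F_j(x)=\sum_{V<V',~\dim V+\dim V'=j}\big(h_{V,V'}(x)-h_{V',V}(x)\big).\]
Both $U_s(x)$ and $U_s(\bar x)$ increase with $s$, so for each $x$ and $j$, at most one of the values of $h$ in this sum is nonzero. It follows that $\widehat F_j$ is $4$-Lipschitz and that $\sum_j|\widehat F_j(x)|=1/6$. Clearly $\widehat F(\bar x)=-\widehat F(x)$. The map $F=\widehat F/(2|\widehat F|)$ now satisfies
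\[|F(x)-F(y)|\le\frac{|\widehat F(x)-\widehat F(y)|}{|\widehat F(x)|}\le4\sqrt{2k}\cdot6\sqrt{2k}\cdot\dist(x,y).\qedhere\]
\end{proof}

\section{A Short Code over the Circle}\label{sec:code}

From now on, $k$ is larger than a suitable absolute constant. We set
\[\ell=2k^{29},\qquad L=k^2,\qquad t=k^{-20},\qquad K=k^{120},\qquad D=k^{840}.\]
These are, respectively, the length of a word, a Lipschitz constant, a smoothing time, the number of moments that the lifting preserves, and a decoding radius. Let $q$ be the least power of $2$ with $q\ge k^{C_0}$, where the absolute constant $C_0$ is chosen large enough for Section~\ref{sec:decode}. Let $\K$ be the field of order $q$, and fix distinct elements $x_1,\ldots,x_\ell\in\K$. We abbreviate $\|\cdot\|_*=\|\cdot\|_{2k^2}$.

A \emph{box} is a set $\Sigma=\Gamma_1\times\cdots\times\Gamma_\ell$, where $\Gamma_j\subseteq\K^2$ and $1\le|\Gamma_j|\le7$. Fix a box $\Sigma$ for this section. For $y\in\Sigma$, let $A_y\in\K[X]^2$ be the pair of polynomials of degree less than $\ell$ with $A_y(x_j)=y_j$ for all $j$.

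\begin{definition}
Let $\Theta=\T^{\K\times\K^2}$. The \emph{codeword} of $\theta\in\Theta$ is the function on $\Sigma$ given by
\[\theta[y]=\sum_{x\in\K}\theta(x,A_y(x))\in\T.\]
A measurable function on $\Theta$ is \emph{folded} if it depends only on the codeword. It is \emph{Lipschitz} if, for every $x\in\K$ and $\eta>0$, moving each of the entries $\theta(x,\cdot)$ by at most $\eta$ changes its value by at most $L\eta$.
\end{definition}

We identify the characters of $\Theta$ with the integer vectors $\chi\in\Z^{\K\times\K^2}$. Let $H_z$ be the operator that multiplies the character $\chi$ by $e^{-z|\chi|^2/q}$. For real $z>0$, we have $H_z\Phi(\theta)=\E\,\Phi(\theta+Z)$, where $Z$ has independent centered Gaussian entries of variance $z/(2\pi^2q)$. A function is called \emph{smooth} if it equals $H_t\Phi$ for a folded $\Phi:\Theta\to[-\frac12,\frac12]$.

\begin{claim}\label{cl:heat}
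The following statements hold.
\begin{enumerate}
\item A product of $j\ge1$ smooth functions equals $H_{t/j}\Psi$ for a folded $\Psi:\Theta\to[-1,1]$.
\item If $f$ is smooth, then at every point, the sum of the squares of its $j$th partial derivatives, over all ordered $j$-tuples of coordinates, is at most $j!\,(2\pi^2q/t)^j$.
\item If $\Phi:\Theta\to\R$ is Lipschitz, then $\|H_t\Phi-\Phi\|_*\le2k^{-7}$.
\end{enumerate}
\end{claim}

\begin{proof}
For Item~1, write the product as $\E\prod_i\Phi_i(\theta+Z_i)$ with independent Gaussian vectors $Z_i$. Their mean $\bar Z$ is independent of the differences $Z_i-\bar Z$, and it is the noise of $H_{t/j}$. Take $\Psi(\theta)=\E\prod_i\Phi_i(\theta+Z_i-\bar Z)$.

For Item~2, put $\varsigma^2=t/(2\pi^2q)$. For a multi-index $\alpha$, integration by parts gives $\partial^\alpha f(\theta)=\varsigma^{-|\alpha|}\E[\Phi(\theta+Z)\mathrm{He}_\alpha(Z/\varsigma)]$. The Hermite polynomials $\mathrm{He}_\alpha$ are orthogonal with squared norms $\alpha!$, and each $\alpha$ of order $j$ corresponds to $j!/\alpha!$ ordered tuples. Bessel's inequality gives the bound.

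For Item~3, we have $|\nabla\Phi|\le L\sqrt q$ almost everywhere, and almost surely
\[\Phi(\theta+Z)-\Phi(\theta)=\int_0^1\langle\nabla\Phi(\theta+uZ),Z\rangle\,du.\]
For each $u$, the point $\theta+uZ$ is uniform and independent of $Z$. Given this point, the integrand is a centered Gaussian of variance at most $L^2t$. Hence its $\|\cdot\|_*$ norm is at most $L\sqrt{2k^2t}\le2k^{-7}$.
\end{proof}

\subsection{Decoding Characters}\label{sec:decode}

Let $\calC$ be the finite subgroup of $\Theta$ that consists of the arrays
\[c(x,b)=\tfrac12\Tr Q_x(b),\]
where $\Tr:\K\to\F_2$ is the trace and each $Q_x$ is a bivariate polynomial over $\K$ of degree at most $6D$. For $\nu\subseteq\Sigma$, define the character
\[\chi_\nu(\theta)=\exp\Big(2\pi\mathrm i\sum_{y\in\nu}\theta[y]\Big).\]
Its values on $\calC$ are $\pm1$.

If $1\le|\nu|\le6D$, then $\chi_\nu$ is nontrivial on $\calC$. Indeed, fix $y\in\nu$. Since $q>6D\ell$, there is an $x$ at which $A_y$ differs from $A_{y'}$ for all other $y'\in\nu$. A suitably scaled product of affine forms vanishes at all these points $A_{y'}(x)$ and has trace $1$ at $A_y(x)$. Take it as $Q_x$, and take the other polynomials to be zero. Thus, for a uniform $c\in\calC$, the signs $\chi_{\{y\}}(c)$, $y\in\Sigma$, are uniform and $6D$-wise independent.

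A character $\chi$ has \emph{type} $\nu$ if $|\nu|\le D$ and $\chi$ agrees with $\chi_\nu$ on $\calC$. By the above, a character has at most one type. Its \emph{weight} $\wt(\chi)$ is the size of its type, or $D+1$ if it has none. Put
\[O_x(\chi)=\{b\in\K^2\mid\chi(x,b)\mbox{ is odd}\}.\]
Note that the Fourier expansion of a folded function involves only folded characters.

\begin{lemma}\label{lem:decode}
Let $\chi$ be a folded character, and let $0\le w\le D$ be an integer. If $|O_x(\chi)|\le w$ for at least $3q/4$ elements $x\in\K$, then $\wt(\chi)\le w$. In particular, every folded character satisfies
\begin{equation}\label{eq:weight}
|\chi|^2/q\ge\wt(\chi)/4.
\end{equation}
\end{lemma}

\begin{proof}
Inequality~\eqref{eq:weight} follows from the first assertion with $w=\wt(\chi)-1$. In proving that assertion, we call a quantity \emph{bounded} if it is $k^{O(1)}$ with an exponent independent of $C_0$. The degree of a rational function is the larger of the degrees of its numerator and denominator.

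Since $\chi$ is trivial on the kernel of the codeword map $\Theta\to\T^\Sigma$, it is the pullback of a character of $\T^\Sigma$, that is, of a vector in $\Z^\Sigma$. Let $\mu\subseteq\Sigma$ be the set of odd coordinates of this vector. For $Q\in\K[Y,Y']$, define
\[\calM_Q=\sum_{y\in\mu}Q(A_y)\in\K[X].\]
Write $O_x=O_x(\chi)$. As $\K$ has characteristic $2$,
\begin{equation}\label{eq:moments}
\calM_Q(x)=\sum_{b\in O_x}Q(b)\quad\mbox{for all }x\in\K,\qquad\mbox{and}\qquad\deg\calM_Q\le\ell\deg Q.
\end{equation}
It suffices to find $\nu\subseteq\Sigma$ with $|\nu|\le w$ such that $\calM_Q=\sum_{y\in\nu}Q(A_y)$ whenever $\deg Q\le6D$. This goal is invariant under linear changes of coordinates in $\K^2$. For a random $\xi\in\K$, the map $(b,b')\mapsto b+\xi b'$ fails to be injective on a given set of size at most $w$ with probability at most $D^2/q$. We may therefore assume that for at least $3q/4-D^2$ elements $x$, the set $O_x$ has size at most $w$ and its points have distinct first coordinates.

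\emph{Step 1: The sets $O_x$ come from rational functions.} Consider the Hankel matrix $(\calM_{Y^{i+j}})_{0\le i,j\le w}$, and let $d$ be its rank over $\K(X)$. At each of the above elements $x$, it specializes to $VV^{\mathsf T}$ for a Vandermonde matrix $V$ with $|O_x|$ independent columns, and thus has rank $|O_x|$. The rank drops below $d$ at only a bounded number of points. So $d\le w$, and at least $0.7q$ of these elements satisfy $|O_x|=d$. Call them \emph{good}.

Suppose that $d\ge1$. Let $W(X,Y)$ be the determinant of the matrix $(\calM_{Y^{i+j}})_{0\le i<d,\,0\le j\le d}$ with the row $(1,Y,\ldots,Y^d)$ appended. It has bounded degree. For good $x$, the Vandermonde factorization shows that $W(x,Y)$ is a nonzero multiple of $\prod_{(b,b')\in O_x}(Y-b)$. Hence an irreducible factor of $W$ of degree $e$ in $Y$ has at least $0.7eq$ zeros, and Theorem~\ref{thm:weil} forces $e\le1$. The roots of $W$ in the variable $Y$ are therefore distinct rational functions $b_1,\ldots,b_d\in\K(X)$ of bounded degree. The entries of the inverse of their Vandermonde matrix also have bounded degree. Define $b_1',\ldots,b_d'\in\K(X)$ by
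\[\sum_ib_i^jb_i'=\calM_{Y^jY'}\qquad(0\le j<d),\]
and put $B_i=(b_i,b_i')$. By~\eqref{eq:moments}, we have $O_x=\{B_1(x),\ldots,B_d(x)\}$ for every good $x$. This is trivially true for $d=0$ as well. It follows that
\begin{equation}\label{eq:identity}
\calM_Q=\sum_{i=1}^dQ(B_i)
\end{equation}
for every $Q$ of bounded degree, because the difference of the two sides has bounded degree and at least $0.7q$ zeros.

\emph{Step 2: The rational functions come from words.} Let $v$ be the order of vanishing at a point of $\overline\K\cup\{\infty\}$. Let $Q$ have degree at most $7$, and let $v_0$ be an integer such that $v(Q(A_y))\ge v_0$ for all $y\in\Sigma$. We claim that $v(Q(B_i))\ge v_0$ for all $i$. For a bounded integer $e\ge1$, applying~\eqref{eq:identity} to $Q^eY^j$ gives
\[v\Big(\sum_iQ(B_i)^eb_i^j\Big)\ge ev_0-\ell D\qquad(0\le j<d).\]
Inverting the Vandermonde matrix yields $e\cdot v(Q(B_i))\ge ev_0-e_0$, where $e_0$ is bounded and independent of $e$. The choice $e=e_0+1$ proves the claim, since $v$ takes integer values.

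Apply the claim to $Q=Y$ and $Q=Y'$, at all finite points and at $\infty$. It shows that $B_i$ is a pair of polynomials of degree less than $\ell$. If $B_i(x_j)\notin\Gamma_j$, then some product $Q$ of at most $7$ affine forms vanishes on $\Gamma_j$ and not at $B_i(x_j)$. This contradicts the claim at the point $x_j$ with $v_0=1$. Thus each $B_i$ equals $A_y$ for some $y\in\Sigma$, and~\eqref{eq:identity} completes the proof.
\end{proof}

\subsection{Lifting to the Long Code}

For $f\in L_2(\Theta)$ and $|\nu|\le D$, let $f_\nu(\theta)=\E_{c\in\calC}[f(\theta+c)\chi_\nu(c)]$. This is the part of the Fourier expansion of $f$ of type $\nu$, and $f_\nu(\theta+c)=\chi_\nu(c)f_\nu(\theta)$ for $c\in\calC$. Write $f^{=w}$ for the part of weight $w$. We say that $f$ has weight at most $w$ if all the characters in its expansion do.

\begin{definition}
The \emph{lift} of $f$ is the function on $\Theta\times\{\pm1\}^\Sigma$ given by
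\[\calL f(\theta,\sigma)=\sum_{|\nu|\le D}f_\nu(\theta)\,\sigma^\nu.\]
For real $f$, let $\widetilde f=\max(-1,\min(1,\calL f))$.
\end{definition}

A random triple $(\theta,\sigma,\sigma')$, with $\sigma,\sigma'\in\{\pm1\}^\Sigma$, is \emph{balanced} if $\theta$ is uniform and $(\theta+c,\sigma,\sigma')$ has the same distribution as $(\theta,\sigma,\sigma')$ for every $c\in\calC$. Balanced pairs are defined in the same way. For example, if $\theta$ is uniform and $\sigma$ is independent of it, then $(\theta,\sigma)$ is balanced, whatever the distribution of $\sigma$. For a balanced triple, averaging over $c$ gives
\begin{equation}\label{eq:planch}
\E\big[\calL f(\theta,\sigma)\,\overline{\calL g(\theta,\sigma')}\big]=\sum_{|\nu|\le D}\E\big[f_\nu(\theta)\,\overline{g_\nu(\theta)}\,(\sigma\sigma')^\nu\big].
\end{equation}
In particular, $\|\calL f\|_2\le\|f\|_2$ and $\E\,\calL f=\E f$ for every balanced pair.

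Under multiplication, types combine by symmetric difference. Hence $\calL(PP')=\calL P\cdot\calL P'$ for all $P,P'\in L_4(\Theta)$ of weight at most $D/2$. To extend this identity to smooth functions, we need an approximation in $L_4$.

\begin{lemma}\label{lem:L4}
If $f$ is a product of at most $10K$ smooth functions, then there is a function $P$ of weight at most $D/2$ with $\|f-P\|_4\le2^{-20K}$.
\end{lemma}

\begin{proof}
By Claim~\ref{cl:heat}, $f=H_u\Psi$, where $t/(10K)\le u\le t$ and $\Psi$ is folded with $|\Psi|\le1$. We use Carleman's weighted form of the Cauchy formula. Put $B=\gamma_0D$ for a small absolute constant $\gamma_0>0$. Then
\[f=\frac1{2\pi\mathrm i}\oint\frac{e^{B(z^4-u^4)}}{z-u}\,H_z\Psi\,dz,\]
where the contour is the triangle bounded by the rays $\arg z=\pm\pi/8$ and the line $\mathrm{Re}\,z=100$. Let $g$ be the contribution of the vertical side. It is real, by symmetry under conjugation. On the two rays, $|e^{Bz^4}|=1$ and $|z-u|\ge u/3$. So Theorem~\ref{thm:stein} gives
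\[\|f-g\|_8\le O(1/u)\,e^{-Bu^4}\le2^{-21K},\]
where we used $Bu^4=\Omega(k^{280})$. In particular, $\|g\|_8\le2$. Applying~\eqref{eq:weight} on the vertical side gives
\[\|g^{=w}\|_2\le e^{O(B)-25w}\qquad(0\le w\le D+1).\]

For $w\le D$, put $m_w(\theta)=(\sum_{|\nu|=w}g_\nu(\theta)^2)^{1/2}$. Then $\|m_w\|_2=\|g^{=w}\|_2$. Moreover, $m_w(\theta)^2\le\E_c\,g(\theta+c)^2$, so $\|m_w\|_8\le2$. For fixed $\theta$, the function $c\mapsto g^{=w}(\theta+c)$ is a polynomial of degree $w$ in $6D$-wise independent signs. Its sixth moment is thus the same as on the full cube. By Theorem~\ref{thm:hyper} and H\"older's inequality,
\[\|g^{=w}\|_6\le5^{w/2}\|m_w\|_6\le5^{w/2}\|m_w\|_2^{1/9}\|m_w\|_8^{8/9}\le e^{O(B)-w}.\]
Subtracting these parts from $g$ shows that $\|g^{=D+1}\|_6\le e^{O(B)}$. Therefore,
\[\|g^{=D+1}\|_4\le\|g^{=D+1}\|_2^{1/4}\|g^{=D+1}\|_6^{3/4}\le e^{O(B)-D}.\]
Take $P=\sum_{w\le D/2}g^{=w}$. For small enough $\gamma_0$, we get $\|g-P\|_4\le e^{O(B)-D/2}\le2^{-21K}$.
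\end{proof}

\begin{lemma}\label{lem:transfer}
Let $f_1,\ldots,f_j$ be smooth. Let $Q$ be a complex polynomial of degree at most $K$ whose coefficients have absolute values summing to at most $2^{K/2}$. For every balanced pair,
\[\big\|\calL\big(Q(f_1,\ldots,f_j)\big)-Q(\widetilde f_1,\ldots,\widetilde f_j)\big\|_2\le2^{-K}.\]
In particular, $|\E\,Q(f_1,\ldots,f_j)-\E\,Q(\widetilde f_1,\ldots,\widetilde f_j)|\le2^{-K}$.
\end{lemma}

\begin{proof}
Let each of $g,g'$ be a product of at most $10K$ smooth functions, and let $P,P'$ be their approximations from Lemma~\ref{lem:L4}. By H\"older's inequality, both $\|gg'-PP'\|_2$ and $\|\calL g\,\calL g'-\calL P\,\calL P'\|_1$ are at most $3\cdot2^{-20K}$. Since $\calL(PP')=\calL P\,\calL P'$, we obtain
\begin{equation}\label{eq:product}
\|\calL(gg')-\calL g\cdot\calL g'\|_1\le\eta,\qquad\mbox{where }\eta=6\cdot2^{-20K}.
\end{equation}

Let $f$ be smooth, and let $I$ be the indicator of the event $|\calL f|>1$. By~\eqref{eq:product}, $\E[I\,|\calL(f^{i+1})|]\ge\E[I\,|\calL(f^i)|]-\eta$ for $0\le i<10K$. As $|f|\le1/2$, it follows that
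\[\Pr[|\calL f|>1]\le\|\calL(f^{10K})\|_1+10K\eta\le2\cdot2^{-10K}.\]

Now let $g$ be a monomial of degree at most $2K$ in the $f_i$, and let $h$ be the same monomial in the $\widetilde f_i$. Outside an event of probability at most $2^{-9K}$, all the factors satisfy $|\calL f_i|\le1$. Telescoping with~\eqref{eq:product} outside this event, and using Cauchy--Schwarz on it, gives
\[\|\calL g-h\|_1\le2K\eta+2\cdot2^{-9K/2}\le2^{-4K}.\]
If the degree is at most $K$, this bound also applies to $g^2$. Thus $\|\calL g\|_2^2\le\E g^2=\E\,\calL(g^2)\le\|h\|_2^2+2^{-4K}$, and
\[\|\calL g-h\|_2^2=\|\calL g\|_2^2-\|h\|_2^2+2\,\E[(h-\calL g)h]\le3\cdot2^{-4K}.\]
Summing over the monomials of $Q$ proves the lemma.
\end{proof}

\subsection{Lists from Lipschitz Functions}

In this subsection, $f=H_t\Phi$, where $\Phi:\Theta\to[-\frac12,\frac12]$ is folded and Lipschitz. Then $f$ is Lipschitz too. Set
\[\lambda=k^5,\qquad\omega=k^{113},\qquad d=k^{215},\qquad s=e^{-k^{26}}.\]
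We first show that $e^{(\pm\lambda+\mathrm i\omega)\widetilde f}$ essentially has degree at most $d$. The point is that $d$ is much smaller than $\omega^2$, which is the degree to be expected if $\widetilde f$ were a normalized sum of many variables.

\begin{lemma}\label{lem:degree}
Let $\zeta=\pm\lambda+\mathrm i\omega$. The Fourier weight above degree $d$ of the function $\sigma\mapsto e^{\zeta\widetilde f(\theta,\sigma)}$, averaged over $\theta$, is at most $se^{-6\lambda}$.
\end{lemma}

\begin{proof}
Put $\psi=e^{\zeta f}$ and $m=k^{27}$. Sample $z\in\{0,\pm1\}^{\K\times\K^2}$ as follows. Choose a uniform $x\in\K$, let each entry $z(x,b)$ independently be a uniform sign with probability $1/d$ and zero otherwise, and let all other entries be zero. Let $z_1,\ldots,z_m$ be independent samples. For $I\subseteq[m]$, let $\partial_I$ be the mixed derivative in the directions $z_i$, $i\in I$.

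Fix a point of $\Theta$. If $|I|=1$, the Lipschitz condition gives $\E|\partial_If|\le L/d$. If $|I|=j\ge2$, then Item~2 of Claim~\ref{cl:heat} gives $\E|\partial_If|^2\le j!\,(20/(td))^j$, because the entries of $z$ are uncorrelated and have variance $1/(qd)$. Since $|\zeta|\le2\omega$, in both cases
\[\E|\zeta\,\partial_If|\le\kappa^{|I|},\qquad\mbox{where }\kappa=\sqrt{40\omega m/(td)}=o(1/m).\]
We have $\partial_{[m]}\psi=\psi\sum_\Pi\prod_{I\in\Pi}\zeta\,\partial_If$, where $\Pi$ ranges over the at most $m^m$ partitions of $[m]$. The factors in each product are independent, so $\E|\partial_{[m]}\psi|\le\|\psi\|_\infty(m\kappa)^m$.

Let $\Delta_z\psi(\theta)=\psi(\theta+z/2)-\psi(\theta)$. The function $\Delta_{z_1}\cdots\Delta_{z_m}\psi$ has $L_1$ norm at most $2^{-m}\|\partial_{[m]}\psi\|_1$ and supremum norm at most $2^m\|\psi\|_\infty$. Hence
\[\E\,\|\Delta_{z_1}\cdots\Delta_{z_m}\psi\|_2^2\le e^\lambda(m\kappa)^m.\]
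The left-hand side equals $\sum_\chi|\widehat\psi(\chi)|^2\big(4\Pr[\langle\chi,z\rangle\mbox{ is odd}]\big)^m$. If $\chi$ is folded and $\wt(\chi)>d$, then by Lemma~\ref{lem:decode}, $|O_x(\chi)|>d$ for at least a quarter of the elements $x$. So $\langle\chi,z\rangle$ is odd with probability at least $(1-e^{-2})/8>1/10$. Therefore,
\[\sum_{\wt(\chi)>d}|\widehat\psi(\chi)|^2\le e^\lambda(3m\kappa)^m\le e^{-m}.\]
This bounds the average Fourier weight of $\calL\psi(\theta,\cdot)$ above degree $d$.

Finally, the Taylor polynomial of $u\mapsto e^{\zeta u}$ of degree $K$ has error at most $2^{-K}$ on $[-1,1]$, and its coefficients have absolute values summing to at most $e^{2\omega}\le2^{K/2}$. By Lemma~\ref{lem:transfer}, for independent uniform $\theta$ and $\sigma$, we have $\|\calL\psi-e^{\zeta\widetilde f}\|_2\le3\cdot2^{-K}$. The lemma follows, as $2e^{-m}+18\cdot4^{-K}\le se^{-6\lambda}$.
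\end{proof}

We now derive the main result of the section.

\begin{theorem}\label{thm:list}
There are sets $J(\theta)\subseteq\Sigma$ of size at most $e^{2k^{26}}$, determined by $\Sigma$, $f$, and $\theta$, such that $J(\theta+c)=J(\theta)$ for all $c\in\calC$ and the following holds. If $(\theta,\sigma,\sigma')$ is a balanced triple in which $\sigma$ and $\sigma'$ always agree on $J(\theta)$, then
\[\|\widetilde f(\theta,\sigma)-\widetilde f(\theta,\sigma')\|_*\le5k^{-2}.\]
\end{theorem}

\begin{proof}
Put $\rho=e^{-t/8}$, and for $y\in\Sigma$ let
\[I_y(\theta)=\sum_{\nu\ni y,~|\nu|\le D}\rho^{-2|\nu|}f_\nu(\theta)^2.\]
These numbers are invariant under shifts by $\calC$. By~\eqref{eq:weight}, $\E\sum_yI_y\le\max_wwe^{-tw/4}\le2/t$. Call $\theta$ \emph{typical} if $\sum_yI_y(\theta)\le e^{2\lambda}$. This fails with probability at most $e^{-\lambda}$. Define $J(\theta)=\{y\mid I_y(\theta)\ge s\}$ for typical $\theta$, and $J(\theta)=\emptyset$ otherwise. Then $|J(\theta)|\le e^{2\lambda}/s\le e^{2k^{26}}$. In Steps 1 and 2 below, $\sigma$ is uniform and independent of $\theta$.

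\emph{Step 1: Large jumps are rare.} Fix a typical $\theta$. Let $W$ contain each element of $\Sigma\setminus J(\theta)$ independently with probability $s$. For a function of $\sigma$, let $\Delta$ denote its change when the signs in $W$ are flipped. The sum $I_W=\sum_{y\in W}I_y$ satisfies
\[\E I_W^2\le s^2e^{4\lambda}+s\sum_{y\notin J(\theta)}I_y^2\le2s^2e^{4\lambda}.\]
Put $\delta=t/8$, so that $2+2\delta\le1+\rho^{-2}$. For each $W$, Theorem~\ref{thm:hyper} gives
\[\|\Delta\widetilde f\|_{2+2\delta}^2\le\|\Delta\calL f\|_{2+2\delta}^2\le\|\Delta T_{1/\rho}\calL f\|_2^2\le4I_W.\]
Averaging over $W$, we get $\E|\Delta\widetilde f|^{2+2\delta}\le32e^{4\lambda}s^{1+\delta}$. Since $s^\delta=e^{-k^6/8}$, Markov's inequality yields
\begin{equation}\label{eq:jump}
\Pr[|\Delta\widetilde f|>1/\omega]\le se^{-6\lambda}.
\end{equation}

\emph{Step 2: Concentration.} A \emph{fiber} is a choice of $\theta$ and of the restriction of $\sigma$ to $J(\theta)$. On a fiber, $\widetilde f$ is a function of the remaining signs. Call the fiber \emph{good} if $\theta$ is typical and three quantities on it are at most $se^{-5\lambda}$: the probability in~\eqref{eq:jump}, and the Fourier weights above degree $d$ of the two functions $e^{(\pm\lambda+\mathrm i\omega)\widetilde f}$. Restricting a fixed set of variables at random does not increase the expected weight above a given degree. So by Lemma~\ref{lem:degree} and Markov's inequality, a random fiber is good with probability at least $1-4e^{-\lambda}$.

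Fix a good fiber and a choice of sign, and put $\varphi=e^{\pm\lambda\widetilde f}$ and $\psi=\varphi e^{\mathrm i\omega\widetilde f}$. Writing $\varphi'$ for the value of $\varphi$ after the flip, we have
\[(\Delta\varphi)^2=4\varphi\varphi'\sinh^2(\lambda\Delta\widetilde f/2),\qquad|\Delta\psi|^2\ge4\varphi\varphi'\sin^2(\omega\Delta\widetilde f/2).\]
Thus $(\Delta\varphi)^2\le2(\lambda/\omega)^2|\Delta\psi|^2$ whenever $|\Delta\widetilde f|\le1/\omega$. Every function $h$ on the fiber satisfies $\E|\Delta h|^2=2\sum_\nu|\widehat h(\nu)|^2(1-(1-2s)^{|\nu|})$. Applying this to $\varphi$ and to $\psi$ gives
\[4s\Var\varphi\le\E(\Delta\varphi)^2\le\frac{2\lambda^2}{\omega^2}\big(4sd\,\E\varphi^2+2se^{-5\lambda}\big)+e^{2\lambda}\cdot se^{-5\lambda}.\]
Since $d\lambda^2/\omega^2=1/k$ and $\E\varphi^2\ge e^{-2\lambda}$, we conclude that $\Var\varphi\le O(1/k)\,\E\varphi^2$. By Chebyshev's inequality, every median of $\varphi$ is at least $\|\varphi\|_2/2$.

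On each fiber, let $\mu$ be the least median of $\widetilde f$. We have shown that on a good fiber, $\E e^{\pm2\lambda(\widetilde f-\mu)}\le4$, and therefore $\Pr[|\widetilde f-\mu|>k^{-2}]\le8e^{-2k^3}$. Averaging over all fibers, and using $|\widetilde f-\mu|\le2$, gives
\begin{equation}\label{eq:junta}
\|\widetilde f-\mu\|_*\le2k^{-2}.
\end{equation}

\emph{Step 3: Balanced triples.} Let $(\theta,\sigma,\sigma')$ be as in the statement, and let $\beta\in\{\pm1\}^\Sigma$ be uniform and independent of it. The triple $(\theta,\beta\sigma,\beta\sigma')$ is balanced as well. Each of $\beta\sigma$ and $\beta\sigma'$ is uniform and independent of $\theta$, and they lie in the same fiber. By~\eqref{eq:junta},
\[\|\widetilde f(\theta,\beta\sigma)-\widetilde f(\theta,\beta\sigma')\|_*\le4k^{-2}.\]
For $i+j=2k^2$, Lemma~\ref{lem:transfer} shows that $\E[\widetilde f(\theta,\sigma)^i\widetilde f(\theta,\sigma')^j]$ is within $2\cdot2^{-K}$ of $\E[\calL(f^i)(\theta,\sigma)\,\calL(f^j)(\theta,\sigma')]$, and likewise for the second triple. By~\eqref{eq:planch}, the latter expectation is the same for both triples. Expanding by the binomial theorem, the moments of order $2k^2$ of the two differences are within $4\cdot2^{2k^2-K}$ of each other. The theorem follows.
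\end{proof}

\section{Hardness Results}\label{sec:hard}

Both of our hardness results are consequences of the following reduction.

\begin{theorem}\label{thm:reduction}
There are a constant $C$ and a deterministic algorithm that, given a $3$-CNF formula of size $n\ge2$ and an integer $k\ge3$, runs in time $n^{k^C}$ and outputs a graph $G$ with the following properties.
\begin{enumerate}
\item If the formula is satisfiable, then $\chi(G)\le3$.
\item Otherwise, $\minrk_\F(\overline G)>k$ for every field $\F$.
\end{enumerate}
\end{theorem}

By increasing $k$ and $C$, we may assume that $k$ is sufficiently large. We keep the parameters from the start of Section~\ref{sec:code}, and put
\[r=2k,\qquad R=k^{28},\qquad M=qk^{12}.\]
Note that $\ell=rR$. We identify $[7]$ with a subset of $\K$.

\subsection{The Reduction}

Let $\calE$ be the instance given by Theorem~\ref{thm:LC}. Put $\calY=([7]^R)^r$ and $\Lambda=([2]^R)^r$. Consider a tuple $e=(e_1,\ldots,e_r)\in\calE^r$, where $e_i=(u_i,v_i,\pi_i)$. For $y\in\calY$ and $S\subseteq[r]$, let $y^S\in\K^\ell$ be the word whose $i$th block is $y_i$ if $i\in S$, and $\pi_i(y_i)$ otherwise. The word $y^S$ determines $y^\emptyset\in\Lambda$, which we call its \emph{projection}.

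For a pair $\tau=(S,S')$ of subsets of $[r]$, let $y^\tau\in(\K^2)^\ell$ be obtained by pairing $y^S$ and $y^{S'}$ coordinatewise. The set $\Sigma_\tau=\{y^\tau\mid y\in\calY\}$ is a box. We identify $y^{(S,S)}$ with $y^S$. Since the maps $\pi_i$ are surjective, the box $\Sigma_{(S,S)}$ does not depend on $e$.

An \emph{array} is a family $a=(a_\tau)_\tau$ with $a_\tau\in[0,1)^{\K\times\K^2}$. We identify this set with $\Theta$ and define
\[\phi_{e,a}:\calY\to\T,\qquad\phi_{e,a}(y)=\sum_\tau a_\tau[y^\tau].\]
A set $S$ \emph{occurs} in $a$ if it is a member of a pair $\tau$ with $a_\tau\ne0$.

Let $X$ consist of all triples $x=(e,a,\beta)$ such that $e\in\calE^r$, $\beta\in\{0,\frac12\}\subseteq\T$, the entries of $a$ are multiples of $1/M$, and at most $(r+1)^2$ of the $a_\tau$ are nonzero. Put $\phi_x=\phi_{e,a}+\beta$ and $\bar x=(e,a,\beta+\frac12)$. Give $X$ the shortest-path pseudometric defined by the following links.
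\begin{itemize}
\item Two points $x,x'$ with the same tuple $e$ are linked with length $\|\phi_x-\phi_{x'}\|_\infty$.
\item Suppose that $e$ and $e'$ differ only in position $i$. Then $(e,a,\beta)$ and $(e',a,\beta)$ are linked with length zero if $u_i=u_i'$ and every set occurring in $a$ contains $i$, or if $v_i=v_i'$ and no set occurring in $a$ contains $i$.
\end{itemize}
The map $x\mapsto\bar x$ is an isometric involution. The reduction outputs $G_X$ if $X$ is separated, and the complete graph on $k+1$ vertices otherwise.

We have $|X|\le2|\calE|^r(4^rM^{q^3})^{(r+1)^2}$ and $|\calY|=7^\ell$, and all link lengths are multiples of $1/M$. So the running time is $n^{k^{O(1)}}$.

\begin{lemma}\label{lem:complete}
If $\calE$ has value $1$, then $X$ is separated and $\chi(G_X)\le3$.
\end{lemma}

\begin{proof}
Fix a labeling that satisfies all constraints. For $x=(e,a,\beta)$, let $h(x)=\phi_x(y)$, where $y_i$ is the label of $u_i$. Along a link, $h$ changes by at most the length of the link. Also, $h(\bar x)=h(x)+\frac12$. Hence $\dist(x,\bar x)\ge\frac12$, and the values of $h$ at adjacent vertices are at circle distance at least $\frac13$. A partition of $\T$ into three half-open arcs of length $\frac13$ thus gives a proper coloring.
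\end{proof}

\subsection{A Cube of Lifted Maps}

Suppose from now on that $X$ is separated and that $\minrk_\F(\overline{G_X})\le k$ for some field $\F$. Fix a map $F:X\to\R^r$ as in Lemma~\ref{lem:odd}. It is $L$-Lipschitz.

Consider the grid $\{0,\frac1M,\ldots,1\}^r$. Two grid points are \emph{neighbors} if they differ by at most $1/M$ in every coordinate. For a grid point $p$ and $S\subseteq[r]$, let $w_S(p)$ be the length of the interval of those $u\in[0,1]$ for which $S=\{i\mid p_i>u\}$. These weights sum to $1$, at most $r+1$ of them are positive, and each changes by at most $2/M$ between neighbors. If $p_i=1$, then all sets of positive weight contain $i$. If $p_i=0$, then none of them does.

For $\tau=(S,S')$, define the amplitude
\[\alpha_\tau(p)=\min\big(1,~2(r+1)w_S(p),~2(r+1)w_{S'}(p)\big).\]
The pair $\tau$ is \emph{active} at $p$ if $\alpha_\tau(p)>0$, and \emph{full} at $p$ if $\alpha_\tau(p)=1$. For each $p$, fix a set $S(p)$ of weight at least $1/(r+1)$. If $p$ and $p'$ are neighbors, then all pairs formed from $S(p)$ and $S(p')$ are full at both points.

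Fix $e\in\calE^r$, which we omit from the notation. Let $X_p$ be the set of points $(e,a,\beta)\in X$ in which $a_\tau=0$ for all pairs $\tau$ that are not active at $p$. For $j\in[r]$ and $\phi:\calY\to\T$, define the usual Lipschitz extension
\[F_{p,j}(\phi)=\min\Big(\tfrac12,~\min_{x\in X_p}\big(F_j(x)+L\|\phi-\phi_x\|_\infty\big)\Big).\]
It is $L$-Lipschitz, takes values in $[-\frac12,\frac12]$, and satisfies $F_{p,j}(\phi_x)=F_j(x)$ for $x\in X_p$. For an array $\theta$, define $\Phi_p(\theta)\in\R^r$ by
\[\Phi_{p,j}(\theta)=\tfrac12\big(F_{p,j}(\phi_{e,a})-F_{p,j}(\phi_{e,a}+\tfrac12)\big),\qquad\mbox{where }a_\tau=\alpha_\tau(p)\,\theta_\tau.\]

\begin{claim}\label{cl:Phi}
The maps $\Phi_p$ have the following properties.
\begin{enumerate}
\item For all $\theta$, we have $|\Phi_p(\theta)|^2=\frac14+O(k^{-6})$. For neighbors $p,p'$, we have $|\Phi_p(\theta)-\Phi_{p'}(\theta)|=O(k^{-6})$.
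\item The map $\Phi_p$ depends on the parts $\theta_\tau$ with $\tau$ full at $p$ only through the function $y\mapsto\sum_{\tau\text{ full}}\theta_\tau[y^\tau]$. It changes sign when $\frac12$ is added to this function. Its coordinates are Lipschitz in each such $\theta_\tau$.
\item If $p_i=1$, then $\Phi_p$ depends on $e_i$ only through $u_i$. If $p_i=0$, then it depends on $e_i$ only through $v_i$.
\end{enumerate}
\end{claim}

\begin{proof}
Rounding the entries of $a$ down to multiples of $1/M$, and taking $\beta=0$, gives a point $x\in X_p$ with $\|\phi_{e,a}-\phi_x\|_\infty\le(r+1)^2q/M=O(k^{-10})$. Since $F$ is odd, $|\Phi_p(\theta)-F(x)|=O(k^{-7})$. Between neighbors, at most $2(r+1)^2$ amplitudes change, each by at most $4(r+1)/M$. So the two rounded points are at distance $O(k^{-9})$. This proves Item~1. Item~2 is immediate from the definition.

For Item~3, replace $e_i$ by another constraint with the same relevant question. The links of length zero show that the values of $F$ on $X_p$ do not change. If $p_i=1$, none of the functions on $\calY$ in the definition of $\Phi_p$ involves $\pi_i$. If $p_i=0$, all of them are fixed functions of $\pi_i(y_i)$ and the other blocks, and $\pi_i$ is surjective. In both cases, the distances between these functions do not change.
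\end{proof}

Write $H^\tau$ and $\calL^\tau$ for the operators $H_t$ and $\calL$ acting on the variable $\theta_\tau$, with the box $\Sigma_\tau$ and with all other parts of $\theta$ held fixed. For a grid point $p$, put $\tau=(S(p),S(p))$ and $f_p=H^\tau\Phi_p$. By Claim~\ref{cl:Phi}, the results of Section~\ref{sec:code} apply to every coordinate of $f_p$ as a function of $\theta_\tau$.

A vector $\sigma\in\{\pm1\}^\Lambda$ induces a vector $\sigma_\tau\in\{\pm1\}^{\Sigma_\tau}$ through $\sigma_\tau(y^\tau)=\sigma(y^\emptyset)$. Define
\[g_p(\theta,\sigma)=\widetilde{f_p}(\theta,\sigma_\tau)\in\R^r,\]
where each coordinate is lifted by $\calL^\tau$ and then truncated. Let $J_p(\theta)\subseteq\Sigma_\tau$ be the union of the sets given by Theorem~\ref{thm:list} for the $r$ coordinates of $f_p$. Let $B_p(\theta)\subseteq\Lambda$ be the projection of $J_p(\theta)$.

\begin{lemma}\label{lem:g}
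Fix $e$ and a grid point $p$. Let the array $\theta$ and the vector $\sigma\in\{\pm1\}^\Lambda$ be uniform and independent. Let $\sigma'$ be obtained from $\sigma$ by resampling the coordinates outside $B_p(\theta)$. Then $g_p(\theta,-\sigma)=-g_p(\theta,\sigma)$ always holds, and each of the following fails with probability at most $2^{-k^2}$.
\begin{enumerate}
\item $|g_p(\theta,\sigma)|\ge1/3$.
\item $|g_p(\theta,\sigma)-g_{p'}(\theta,\sigma)|\le1/100$, for any fixed neighbor $p'$ of $p$.
\item $|g_p(\theta,\sigma)-g_p(\theta,\sigma')|\le1/100$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\calC$ contains an element whose codeword is the constant $\frac12$. Adding it to $\theta_\tau$ negates $f_p$ and multiplies a part of type $\nu$ by $(-1)^{|\nu|}$. So only types of odd size appear in $f_p$, and $g_p$ is odd in $\sigma$.

By Markov's inequality, it suffices to bound by $O(1/k)$ the $\|\cdot\|_*$ norms of $|g_p|^2-\frac14$ and of the two distances. We apply Lemma~\ref{lem:transfer} and Theorem~\ref{thm:list} with the other parts of $\theta$ fixed, and then average the resulting moment bounds.

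For Item~1, Claims~\ref{cl:heat} and~\ref{cl:Phi} give $\||f_p|^2-\frac14\|_*=O(k^{-6})$. Lemma~\ref{lem:transfer}, applied to the polynomial $(|f_p|^2-\frac14)^{2k^2}$, gives the same bound for $g_p$.

For Item~3, the triple $(\theta_\tau,\sigma_\tau,\sigma'_\tau)$ is balanced, because $B_p(\theta)$ is invariant under shifts of $\theta_\tau$ by $\calC$. Its two sign vectors agree on $J_p(\theta)$. Theorem~\ref{thm:list} therefore bounds the norm of the distance by $5rk^{-2}=O(1/k)$.

For Item~2, put $S=S(p)$, $S'=S(p')$, and $\tau'=(S',S')$. We argue for one coordinate at a time. Lemma~\ref{lem:transfer} shows that if two functions are smooth in the same variable and are $O(k^{-6})$-close in $\|\cdot\|_*$, then so are their truncated lifts in that variable. Together with Claims~\ref{cl:heat} and~\ref{cl:Phi}, this settles the case $S=S'$. Otherwise, put $\tau''=(S,S')$ and
\[h=H^\tau H^{\tau'}H^{\tau''}\Phi_p.\]
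This function is smooth in each of the three variables, and it is $O(k^{-6})$-close to both $f_p$ and $f_{p'}$. So it remains to compare the truncations of $\calL^\tau h(\theta,\sigma_\tau)$ and $\calL^{\tau'}h(\theta,\sigma_{\tau'})$.

Decompose $h$ by types in the variable $\theta_{\tau''}$, and consider the part of type $\nu\subseteq\Sigma_{\tau''}$. A shift of $\theta_\tau$ by the element of $\calC$ with polynomials $Q_x(Y,Y')$ has the same effect on $h$, and on this part, as a shift of $\theta_{\tau''}$ by the element with polynomials $Q_x(Y,Y)$. Indeed, the two shifts give the same function on $\calY$. Hence this part also has a single type in the variable $\theta_\tau$, namely the image of $\nu$ in $\Sigma_\tau$ with multiplicities reduced modulo $2$. The lift $\calL^\tau$, evaluated at $\sigma_\tau$, thus multiplies it by $\prod_{y^{\tau''}\in\nu}\sigma(y^\emptyset)$. By the symmetric argument, $\calL^{\tau'}$ multiplies it by the same sign.

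The remaining part of $h$, of weight $D+1$, has $L_2$ norm at most $e^{-tD/4}$ by~\eqref{eq:weight}. So the two lifts are within $2e^{-tD/4}$ in $L_2$. Their truncations are bounded by $1$, and are therefore $O(k^{-6})$-close in $\|\cdot\|_*$. Summing over the $r$ coordinates proves Item~2.
\end{proof}

\subsection{Soundness}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Item~1 is Lemma~\ref{lem:complete}. For Item~2, suppose that $\calE$ has value at most $2^{-\gamma R}$. If the output is the complete graph, then its complement has minrank $k+1$ over every field. Otherwise, assume for contradiction that $\minrk_\F(\overline{G_X})\le k$ for some $\F$, and use the objects defined above. Choose $e$, $\theta$, and $\sigma$ uniformly and independently.

\emph{Step 1: Opposite faces give inconsistent lists.} For $i\in[r]$, let $U_i\subseteq[7]^R$ be the set of $i$th blocks of the words in $\bigcup_{p:\,p_i=1}J_p(\theta)$. Let $V_i\subseteq[2]^R$ be the set of $i$th blocks of the words in $\bigcup_{p:\,p_i=0}J_p(\theta)$. The grid has $2^{O(k\log k)}$ points, so both sets have size at most $e^{k^{27}}$.

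Fix $\theta$ and all the constraints other than $e_i$. By Item~3 of Claim~\ref{cl:Phi}, $U_i$ is a function of $u_i$, and $V_i$ is a function of $v_i$. Label each question by a random member of its set, or arbitrarily if the set is empty. This labeling shows that
\[\Pr[\pi_i(U_i)\cap V_i\ne\emptyset]\le e^{2k^{27}}\cdot2^{-\gamma R}=o(1/r).\]
Thus, with probability $1-o(1)$,
\begin{equation}\label{eq:disjoint}
\pi_i(U_i)\cap V_i=\emptyset\qquad\mbox{for all }i\in[r].
\end{equation}

\emph{Step 2: Fixing the randomness.} Partition $\Lambda$ into classes $\Lambda_1,\ldots,\Lambda_{r+1}$ as follows. For $i\le r$, a word belongs to $\Lambda_i$ if $i$ is the first index for which its $i$th block lies outside $V_i$. It belongs to $\Lambda_{r+1}$ if there is no such index. For $\eps\in\{\pm1\}^{r+1}$, let $\sigma^{(\eps)}$ be obtained from $\sigma$ by multiplying it by $\eps_i$ on $\Lambda_i$ for each $i$. The partition depends only on $e$ and $\theta$, so conditioned on them, each $\sigma^{(\eps)}$ is uniform. Write $g(p,\eps)=g_p(\theta,\sigma^{(\eps)})$.

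We claim that with probability $1-o(1)$, the following hold for all $p$, $p'$, $\eps$, and $\eps'$.
\begin{enumerate}
\item[(a)] $|g(p,\eps)|\ge1/3$.
\item[(b)] $|g(p,\eps)-g(p',\eps)|\le1/100$ if $p$ and $p'$ are neighbors.
\item[(c)] $|g(p,\eps)-g(p,\eps')|\le2/100$ if $\eps_i=\eps_i'$ for all $i$ with $\Lambda_i\cap B_p(\theta)\ne\emptyset$.
\end{enumerate}
By Lemma~\ref{lem:g}, each instance of (a) or (b) fails with probability at most $2^{-k^2}$. For (c), condition on $e$ and $\theta$. When its hypothesis holds, $\sigma^{(\eps)}$ and $\sigma^{(\eps')}$ are uniform and agree on $B_p(\theta)$. Compare both with a third vector that agrees with them on $B_p(\theta)$ and is independently uniform elsewhere. Item~3 of Lemma~\ref{lem:g} then bounds the overall failure probability by $2\cdot2^{-k^2}$. There are $2^{O(k\log k)}$ instances in total, which proves the claim. Fix $e$, $\theta$, and $\sigma$ that satisfy~\eqref{eq:disjoint}, (a), (b), and (c).

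\emph{Step 3: An odd map without zeros.} Let $z$ be a point on the boundary of $[-1,1]^{r+1}$ whose coordinates are multiples of $1/M$, and put $p=p(z)=(|z_1|,\ldots,|z_r|)$. We claim that
\begin{equation}\label{eq:null}
z_i=0\quad\Longrightarrow\quad\Lambda_i\cap B_p(\theta)=\emptyset.
\end{equation}
If $i\le r$ and $z_i=0$, then $p_i=0$. So every word of $B_p(\theta)$ has its $i$th block in $V_i$ and lies outside $\Lambda_i$. If $z_{r+1}=0$, then $p_j=1$ for some $j\le r$. So every word of $B_p(\theta)$ has its $j$th block in $\pi_j(U_j)$, and by~\eqref{eq:disjoint} it lies outside $\Lambda_{r+1}$.

Say that $\eps$ \emph{fits} $z$ if $\eps_iz_i\ge0$ for all $i$. Choose vectors $\eps(z)$ fitting $z$ such that $\eps(-z)=-\eps(z)$, and define
\[h(z)=g(p(z),\eps(z))\in\R^r.\]
By Lemma~\ref{lem:g}, $h(-z)=-h(z)$. By~\eqref{eq:null} and (c), replacing $\eps(z)$ by any other vector that fits $z$ changes this value by at most $2/100$. If $z$ and $z'$ differ by at most $1/M$ in each coordinate, then some $\eps$ fits both, and (b) gives $|h(z)-h(z')|\le5/100$.

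Extend $h$ multilinearly to each grid cell of the boundary of $[-1,1]^{r+1}$. The extension is continuous and odd. On a cell, it stays within $5/100$ of its value at a corner, which has norm at least $1/3$ by (a). Hence it has no zero, contradicting Theorem~\ref{thm:BU}.
\end{proof}

We conclude by deriving the theorems stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:polylog}]
We may assume that $C$ is an integer and that $n$ is large. Apply Theorem~\ref{thm:reduction} with $k=\lceil\log_2n\rceil$. The output has at most $2^{k^{C+1}}$ vertices. Add isolated vertices until it has exactly $N=2^{k^{C+1}}$ vertices, which preserves both items of that theorem. Then $k=(\log_2N)^c$ for $c=1/(C+1)$, and $N$ is quasi-polynomial in $n$. A polynomial-time algorithm for the gap problem would therefore decide $3$-SAT in quasi-polynomial time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:const}]
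For the constant $k=k_2$, the reduction of Theorem~\ref{thm:reduction} runs in polynomial time. By~\eqref{eq:sandwich}, the graph $G$ proves Item~1 and its complement proves Item~2.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} M.~Alishahi and F.~Meunier. Topological bounds for graph representations over any field. arXiv:1909.06823, 2019.

\bibitem{ALMSS} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan, and M.~Szegedy. Proof verification and the hardness of approximation problems. {\em J. ACM}, 45(3), 1998.

\bibitem{AP} Y.~Aubry and M.~Perret. A Weil theorem for singular curves. In {\em Arithmetic, Geometry and Coding Theory}. De Gruyter, 1996.

\bibitem{BBJK} Z.~Bar-Yossef, Y.~Birk, T.~S. Jayram, and T.~Kol. Index coding with side information. In {\em FOCS}, 2006.

\bibitem{Short} B.~Barak, P.~Gopalan, J.~H{\aa}stad, R.~Meka, P.~Raghavendra, and D.~Steurer. Making the long code shorter. {\em SIAM J. Comput.}, 44(5), 2015.

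\bibitem{BBKO} L.~Barto, J.~Bul\'{\i}n, A.~Krokhin, and J.~Opr\v{s}al. Algebraic approach to promise constraint satisfaction. {\em J. ACM}, 68(4), 2021.

\bibitem{BKR} A.~Bhangale, Krishna Priya KM, and S.~Rubin-Toles. Hardness of coloring $2$-colorable $3$-uniform hypergraphs with $\log^{\Omega(1)}n$ colors. arXiv:2610.37869, 2026.

\bibitem{Bourgain} J.~Bourgain. On the distribution of the Fourier spectrum of Boolean functions. {\em Israel J. Math.}, 131, 2002.

\bibitem{CH} D.~Chawin and I.~Haviv. Improved NP-hardness of approximation for orthogonality dimension and minrank. arXiv:2301.00732, 2023.

\bibitem{CH2} D.~Chawin and I.~Haviv. New hardness results for low-rank matrix completion. arXiv:2506.18440, 2025.

\bibitem{DKYY} K.~Deguchi, K.~Kawarabayashi, H.~Yoneda, and M.~Yoneda. An $O(n^{0.1537})$-coloring algorithm for 3-colorable graphs. arXiv:2610.35859, 2026.

\bibitem{DRS} I.~Dinur, O.~Regev, and C.~Smyth. The hardness of 3-uniform hypergraph coloring. {\em Combinatorica}, 25(5), 2005.

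\bibitem{FMW} Y.~Fei, D.~Minzer, and S.~Wang. On the hardness of $4$-to-$1$ games with perfect completeness. arXiv:2610.12378, 2026.

\bibitem{Friedgut} E.~Friedgut. Boolean functions with low average sensitivity depend on few coordinates. {\em Combinatorica}, 18(1), 1998.

\bibitem{GRT} V.~Guruswami, X.~Ren, and S.~Tang. Strong inapproximability for a promise rank problem. arXiv:2605.11545, 2026.

\bibitem{Haemers} W.~Haemers. An upper bound for the Shannon capacity of a graph. In {\em Algebraic Methods in Graph Theory}. North-Holland, 1981.

\bibitem{Haviv} I.~Haviv. Topological bounds on the dimension of orthogonal representations of graphs. arXiv:1811.11488, 2018.

\bibitem{KS} S.~Khot and R.~Saket. Hardness of coloring 2-colorable 12-uniform hypergraphs with $2^{(\log n)^{\Omega(1)}}$ colors. In {\em FOCS}, 2014.

\bibitem{LS} M.~Langberg and A.~Sprintson. On the hardness of approximating the network coding capacity. In {\em ISIT}, 2008.

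\bibitem{Lovasz} L.~Lov\'asz. On the Shannon capacity of a graph. {\em IEEE Trans. Inform. Theory}, 25(1), 1979.

\bibitem{Matousek} J.~Matou\v{s}ek. {\em Using the Borsuk--Ulam Theorem}. Springer, 2003.

\bibitem{MN} M.~Mendel and A.~Naor. Nonlinear spectral calculus and super-expanders. {\em Publ. Math. IH\'ES}, 119, 2014.

\bibitem{OD} R.~O'Donnell. {\em Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{OpenAI} OpenAI. Hardness of finding large independent sets in three-colorable graphs. Preprint, \url{https://github.com/openai/math}, September 2026.

\bibitem{Peeters} R.~Peeters. Orthogonal representations over finite fields and the chromatic number of graphs. {\em Combinatorica}, 16(3), 1996.

\bibitem{Peterson} W.~W. Peterson. Encoding and error-correction procedures for the Bose--Chaudhuri codes. {\em IRE Trans. Inform. Theory}, 6(4), 1960.

\bibitem{Raz} R.~Raz. A parallel repetition theorem. {\em SIAM J. Comput.}, 27(3), 1998.

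\bibitem{Stein} E.~M. Stein. {\em Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}. Princeton University Press, 1970.

\bibitem{WZ} M.~Wrochna and S.~\v{Z}ivn\'y. Improved hardness for $H$-colourings of $G$-colourable graphs. In {\em SODA}, 2020.

\end{thebibliography}

\end{document}
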